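\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\e}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title{A rate of flatness for Littlewood polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It was recently discovered that a polynomial with $n$ coefficients, each equal to $-1$ or $1$, can have modulus $(1+o(1))\sqrt{n}$ on the whole unit circle. The proof gives no rate of convergence. We show that, for all large $n$, the relative error can be made smaller than $\exp(-(\log n)^\gamma)$, where $\gamma$ is any constant less than $(3-\sqrt{5})/2=0.3819\ldots$. Consequently there are binary sequences of every large length $n$ with merit factor at least $\exp((\log n)^\gamma)$, and binary sequences with peak sidelobe level at most $\sqrt{n}\exp(-(\log n)^\gamma)$. The construction uses Gauss sums to place the increments of a martingale on disjoint sets of frequencies, and it is applied repeatedly to its own output.
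\end{abstract}

\maketitle

\section{Introduction}

Let $\norm{f}_\alpha$ denote the $L^\alpha$ norm of a polynomial $f$ with respect to normalised arc length on the unit circle. A \emph{Littlewood polynomial of length $n$} is a polynomial $\sum_{k=0}^{n-1}a_kz^k$ in which each $a_k$ is $-1$ or $1$. Its $L^2$ norm is $\sqrt{n}$, and it has been asked since the work of Erd\H{o}s~\cite{Erd1957} and Littlewood~\cite{Lit1966} how close to $\sqrt{n}$ its modulus can stay. Erd\H{o}s conjectured that $\norm{f}_\infty/\norm{f}_2$ is bounded away from $1$ for $n>1$, and Golay~\cite{Gol1982} conjectured the same for $\norm{f}_4/\norm{f}_2$.

For a long time the best examples came from characters of finite fields. G\"unther and Schmidt~\cite{GunSch2017} determined the limit of $\norm{f}_{2q}/\norm{f}_2$ for Fekete, shifted Fekete, and Galois polynomials and every positive integer $q$. Other norms and the Mahler measure are treated in~\cite{KluLamMun2023} and~\cite{BobKluSha2025}. None of these families is asymptotically flat. The smallest limit of $(\norm{f}_4/\norm{f}_2)^4$ obtained from them and their variants is $1+1/6.342\ldots$, due to Jedwab, Katz, and Schmidt~\cite{JedKatSch2013}.

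Balister, Bollob\'as, Morris, Sahasrabudhe, and Tiba~\cite{BalBolMorSahTib2020} found Littlewood polynomials whose modulus lies between two constant multiples of $\sqrt{n}$. In two preprints of 2026, OpenAI~\cite{Ope2026a},~\cite{Ope2026b} disproved both conjectures above and showed that Littlewood polynomials can be \emph{ultraflat}, which means that $\abs{f(z)}/\sqrt{n}\to1$ uniformly on the unit circle. These results are qualitative: the auxiliary objects in the proofs, among them a nearly perfect matching in a hypergraph, are fixed before $n$ tends to infinity. For complex coefficients of modulus one, the corresponding theorem of Kahane~\cite{Kah1980} holds with a power saving (see Bombieri and Bourgain~\cite{BomBou2009}).

In this paper we prove that Littlewood polynomials can be ultraflat with a relative error that decays faster than every power of $\log n$ (see Theorem~\ref{thm:main}). This is fast enough to give a new bound for the peak sidelobe level of binary sequences (see Corollary~\ref{cor:psl}).

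\section{Results}

Throughout the paper,
\[
\gamma_0=\frac{3-\sqrt{5}}{2}=0.3819\ldots.
\]

\begin{theorem}
\label{thm:main}
Let $0<\gamma<\gamma_0$. For every sufficiently large $n$, there is a Littlewood polynomial $f$ of length $n$ such that
\[
\bigg\lvert\frac{\abs{f(z)}}{\sqrt{n}}-1\bigg\rvert\le\exp\big(-(\log n)^\gamma\big)\quad\text{whenever $\abs{z}=1$}.
\]
\end{theorem}

The same bound then holds for the relative distance from $\sqrt{n}$ of every $L^\alpha$ norm of $f$ and of its Mahler measure.

The \emph{aperiodic autocorrelations} of a real sequence $(a_0,\dots,a_{n-1})$ are the numbers $C(u)=\sum_ka_ka_{k+u}$. If the sequence is binary, meaning that it consists of the coefficients of a Littlewood polynomial $f$, then its \emph{merit factor} is
\[
\frac{n^2}{\sum_{u\ne0}C(u)^2}=\frac{n^2}{\norm{\,\abs{f}^2-n\,}_2^2},
\]
and its \emph{peak sidelobe level} is $\max_{u\ne0}\abs{C(u)}$. Both quantities are surveyed in~\cite{Sch2016}. Our first corollary is immediate.

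\begin{corollary}
\label{cor:merit}
Let $0<\gamma<\gamma_0$. For every sufficiently large $n$, some binary sequence of length $n$ has merit factor at least $\exp((\log n)^\gamma)$.
\end{corollary}

The best bound for the peak sidelobe level that we know in the literature is $O(\sqrt{n})$, proved recently by Kasugai~\cite{Kas2026}. A random perturbation of the polynomials in Theorem~\ref{thm:main} gives the following.

\begin{corollary}
\label{cor:psl}
Let $0<\gamma<\gamma_0$. For every sufficiently large $n$, some binary sequence of length $n$ has peak sidelobe level at most $\sqrt{n}\,\exp(-(\log n)^\gamma)$.
\end{corollary}

We do not obtain a power saving in any of these statements, and we have no reason to believe that $\gamma_0$ is best possible. It arises as follows. Given a construction that achieves accuracy $2^{-m}$ at length about $\exp(m^\beta)$, we produce one in which $\beta$ is replaced by $3-1/\beta$. This gives the exponents
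\[
3,\ \frac{8}{3},\ \frac{21}{8},\ \frac{55}{21},\ \dots,
\]
which converge to $1/\gamma_0$.

The iteration is started with three lemmas from~\cite{Ope2026a} and~\cite{Ope2026b}. From those papers we also take the idea of approaching a function with values $\pm1$ by symmetric steps whose size is the remaining distance to $\pm1$. Quadratic phases and random rounding go back to Littlewood~\cite{Lit1966}, K\"orner~\cite{Kor1980}, and Kahane~\cite{Kah1980}. Our way of separating spectra by means of lines in a finite plane is that of McFarland's difference sets~\cite{McF1973}. The main new ingredients are the cyclic product in Section~\ref{sec:cycle} and the use of Gauss sums in Section~\ref{sec:gauss}.

In Section~\ref{sec:hosts} we reduce Theorem~\ref{thm:main} to four propositions, which are proved in Sections~\ref{sec:first}--\ref{sec:rounding}. The last section also contains the proof of Corollary~\ref{cor:psl}.

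\section{Hosts}
\label{sec:hosts}

We write $e(x)=\exp(2\pi ix)$, $\T=\R/\Z$, and $\sinc x=\sin(\pi x)/(\pi x)$. Finite groups carry the uniform probability measure, while their duals and $\Z$ carry counting measure. We fix a smooth even function $\psi:\R\to[0,1]$, supported in $[-1,1]$, with $\psi(0)=1$ and $\widehat\psi\ge0$. The Legendre symbol to any odd prime modulus is denoted by $\chi$.

The evaluation of the modulus of a Gauss sum gives the following fact, which we call~(G). If $l_1,\dots,l_k$ are independent linear forms on $\F_p^d$ and $\chi_1,\dots,\chi_k$ are nontrivial multiplicative characters, vanishing at $0$, then the Fourier transform of $\prod_i\chi_i\circ l_i$ has modulus $p^{-k/2}$ at the points $\sum_ic_il_i$ with all $c_i\ne0$, and is zero elsewhere. We also use that $[x,x+x^{2/3}]$ contains at least $x^{1/2}$ primes for large $x$ (Ingham~\cite{Ing1937}).

Let $A=\prod_{d=1}^D\Z/P_d\Z$. We identify $A$ with its dual, so that every $j\in\Z^D$ defines a character of $A$. For a product of two such groups of coprime orders, the character defined by $j$ is the pair of the characters defined by $j$. By the Chinese remainder theorem, such a product is a group of the same kind. A \emph{box} is a set
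\[
B=\prod_{d=1}^D[0,L_d)\times A\times\{0,\dots,L_0-1\}\subseteq\R^D\times A\times\Z,
\]
and its measure is $\abs{B}=L_0L_1\cdots L_D$. For a function $h(t,x,k)$ on this group, with Fourier transform $\widehat h$ on $\R^D\times A\times\T$, put
\[
\norm{h}_*=\abs{A}^{1/2}\sup_{\xi\in\R^D,\ \theta\in\T}\ \sum_{j\in\Z^D}\abs{\widehat h(\xi-j,j,\theta)}.
\]
We call the set $\{(\xi-j,j,\theta):j\in\Z^D\}$ an \emph{alias class}. These classes partition the dual group as $\xi$ ranges over $\prod_d[0,P_d)$ and $\theta$ over $\T$. Hence $\norm{h}_2\le\norm{h}_*$, with equality if $\abs{\widehat h}$ is constant on a set that meets each alias class once and is zero elsewhere.

A \emph{$(\delta,\e)$-host} of dimension $D$ is a real function $h$, smooth in $t$, that vanishes outside a box $B$ with integral sides, where $\abs{A}$ is odd, and satisfies
\[
\abs{h}\le1,\qquad \norm{h}_2^2\ge(1-\delta)\abs{B},\qquad \norm{h}_*^2\le(1+\e)\norm{h}_2^2.
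\]
Its \emph{size} is the binary logarithm of the largest of $\abs{A}$, $\abs{B}$, and the Lipschitz constant of $h$ in $t$.

Two discrete variables $k\in[0,L_0)$ and $k'\in[0,L_0')$ can always be merged into the single variable $k+L_0k'$. This restricts the Fourier transform to a curve, and so does not increase $\norm{h}_*$. We do this without comment.

\begin{lemma}
\label{lem:operations}
Let $h$ be continuous and vanish outside a box $B$.
\begin{enumerate}[(i)]
\item We have $\norm{h\otimes h'}_*\le\norm{h}_*\norm{h'}_*$ for every other such function $h'$.
\item Suppose that $L_dP_d$ is an integer. Let $f$ be obtained from $h$ by substituting $t_d=t^0+k'/P_d$ and $x_d=x^0+k'$, where $k'$ is a new discrete variable and $0\le t^0<1/P_d$. Then $f$ vanishes outside a box of measure $P_d\abs{B}$ and, suppressing the other variables,
\[
\abs{\widehat f(\theta')}\le P_d\sum_{j\in\Z}\abs{\widehat h(P_d\theta'-j,j)}.
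\]
In particular $\norm{f}_*^2\le P_d\norm{h}_*^2$. The average of $\norm{f}_2^2$ over $t^0$ and $x^0$ is $P_d\norm{h}_2^2$.
\item Let $D\ge2$ and let $p$ be an odd prime not dividing $\abs{A}$. For $s\in\F_p$, define $h_s=h\cdot\chi(y_1+sy_2)$, with $A$ replaced by $A\times\F_p^2$. Then the functions $h_s$ have disjoint spectra, and the sum of $\sum_s\abs{\widehat{h_s}}$ over an alias class is at most $(p\abs{A})^{-1/2}\norm{h}_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear, (ii) is the Poisson summation formula, and (iii) follows from~(G).
\end{proof}

Multiplication by a dilate of $\psi$ in one of the variables $t_d$ or $k$ convolves the Fourier transform with a probability measure. It therefore does not increase $\norm{\,\cdot\,}_*$.

In the following four propositions, $m$ is a sufficiently large integer.

\begin{proposition}
\label{pro:first}
For fixed $\delta>0$, there is a $(\delta,2^{-m})$-host of dimension $3$ and size $O(m)$.
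\end{proposition}

\begin{proposition}
\label{pro:sharpen}
Let $a$ be an integer with $(\log m)^2\le a\le m$. If there is a $(2^{-a},2^{-a})$-host of dimension $1$ and size at most $m$, then there is a $(2^{-a/3},2^{-m})$-host of dimension $3$ and size $O(m)$.
\end{proposition}

\begin{proposition}
\label{pro:step}
There is an absolute constant $a_0$ with the following property. If $a_0\le a\le m/2$ and there is a $(2^{-a},2^{-m})$-host of dimension $3$ and size $O(m)$, then there is a $(2^{-m/2},2^{-m/2})$-host of dimension $1$ and size $O(m^3(\log m)^2/a)$.
\end{proposition}

\begin{proposition}
\label{pro:round}
There is an absolute constant $C$ with the following property. If there is a $(2^{-m},2^{-m})$-host of dimension $1$ and size at most $S$, where $S\ge m$, and if $CS\le\log n\le m^{10}$, then some Littlewood polynomial $f$ of length $n$ satisfies $\big\lvert\abs{f(z)}/\sqrt{n}-1\big\rvert\le2^{-m/40}$ on the unit circle.
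\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call $\beta>1$ \emph{admissible} if, for all large $m$, there is a $(2^{-m},2^{-m})$-host of dimension $1$ and size at most $m^\beta$. By Propositions~\ref{pro:first} and~\ref{pro:step}, every $\beta>3$ is admissible. If $\beta$ is admissible, then Proposition~\ref{pro:sharpen} applies with $a=\lfloor m^{1/\beta}\rfloor$, and Proposition~\ref{pro:step} shows that every number greater than $3-1/\beta$ is admissible. By iteration, so is every number greater than $(3+\sqrt5)/2=1/\gamma_0$. Choose $\beta$ with $1/\gamma_0<\beta<\min(3,1/\gamma)$ and apply Proposition~\ref{pro:round} with $m=\lfloor(C^{-1}\log n)^{1/\beta}\rfloor$.
\end{proof}

From now on $\e=2^{-m}$. We call a quantity \emph{negligible} if it is $O(\e m^{O(1)})$, and we write $x\approx y$ if $x/y-1$ is negligible.

\section{The first host}
\label{sec:first}

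Here we prove Proposition~\ref{pro:first}. Call a finite symmetric subset of $\Z^d\setminus\{0\}$ \emph{nonparallel} if it consists of at least two pairs $\pm s$ and no two pairs lie on the same line through the origin. We quote three results. The first two are in~\cite[Section~4]{Ope2026b} and the third is~\cite[Lemma~3.1]{Ope2026a}.

\begin{lemma}[OpenAI]
\label{lem:quoted}
\leavevmode
\begin{enumerate}[(i)]
\item For every $\delta>0$, there is a real trigonometric polynomial $P$ on some torus $\T^d$, with nonparallel spectrum, such that $\abs{P}\le1$ and $\norm{P}_2^2\ge1-\delta$.
\item Let a finite symmetric set of nonzero reals $\beta$ and $\alpha>0$ be given. There is a function $g:[-1/2,1/2]\to[0,1]$ such that, for all large $T$ and each $\beta$, some trigonometric polynomial $f_\beta$ satisfies
\[
\abs{f_\beta(y)-g(y)e(T\beta y^2/2)}\le\alpha\quad\text{for $\abs{y}\le1/2$}
\]
and has exactly $n_\beta=2\lfloor T\abs{\beta}/2\rfloor+1$ nonzero coefficients, all of modulus $n_\beta^{-1/2}$. Moreover $f_{-\beta}=\overline{f_\beta}$.
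\item Let positive weights $w_s=w_{-s}$ with sum less than $1$ be attached to the elements of a nonparallel subset of $\Z^d$. Then there are $H\ge1$ and $\theta_1,\dots,\theta_H\in\T^d$ such that the closed arcs in $\T$ with centre $s\cdot\theta_i$ and length $w_s/H$ are pairwise disjoint.
\end{enumerate}
\end{lemma}

The argument in~\cite[Section~4]{Ope2026b} gives the next lemma with an approximate equality. We repeat it since we need equality.

\begin{lemma}
\label{lem:exact}
For every $\delta>0$, there are a real trigonometric polynomial $F$ on a torus, with nonparallel spectrum, and a real vector $v$ such that $\abs{F}\le1$, $1-2\delta\le\norm{F}_2^2<1$, and $\abs{\widehat F(s)}^2=\abs{s\cdot v}$ on the spectrum of $F$.
\end{lemma}

\begin{proof}
Let $P=\sum_sb_se(s\cdot y)$ be as in Lemma~\ref{lem:quoted}~(i), with spectrum $\{\pm s_1,\dots,\pm s_D\}$, and let $v_0$ be orthogonal to no $s_j$. Choose $w_j^0$ orthogonal to $s_j$ and to no other $s_i$. For suitable $w_j^1$, the vectors $w_j=w_j^0+\tau w_j^1$ satisfy
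\[
\tau^{-1}\prod_j\abs{s\cdot w_j}\to\abs{b_s}^2/\abs{s\cdot v_0}\quad\text{as $\tau\to0^+$}
\]
for each $s$ in the spectrum. Given $\alpha>0$, fix a small $\tau$ and then a large $T$, and put
\[
F(y,z)=\sum_sb_s\,e(s\cdot y)\prod_{j=1}^Df_{s\cdot w_j}(z_j).
\]
This differs from $\prod_jg(z_j)\,P(y+T\sum_jw_jz_j^2/2)$ by $O_P(\alpha)$. The nonzero coefficients of $F$ at frequencies $(s,\cdot)$ have a common modulus, whose square is $(1+O(\alpha))\abs{s\cdot v_0}/(\tau T^D)$. Multiply each $b_s$ by a factor $1+O(\alpha)$ to remove this error, and then divide $F$ by $1+O_P(\alpha)$. For small $\alpha$, the result has the required properties with $v$ a multiple of $(v_0,0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:first}]
Take $F$ and $v$ from Lemma~\ref{lem:exact} and apply Lemma~\ref{lem:quoted}~(iii) with $w_s=\abs{s\cdot v}$. The part of $[0,1/2]$ not covered by the arcs consists of finitely many intervals, with centres $c_i$ and lengths $l_i$, and $l=\sum_il_i\le\delta$. Partition $[0,1]$ into $H$ equal intervals $I_i$, and also into intervals $J_i$ of lengths $l_i/l$. For each of these intervals $J$, let $x_J$ be its centre. Let $\phi_J$ be a smooth function with values in $[0,1]$, supported in the interior of $J$, equal to $1$ at distance at least $\e$ from the endpoints, and with $k$-th derivative $O_k(\e^{-k})$. Put $L=\e^{-4}$, $x=t/L$, and
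\begin{multline*}
h(t)=\sum_i\phi_{I_i}(x)\,F\big(\theta_it+Lv(x-x_{I_i})^2/2\big)\\
+2\sqrt{l}\,\sum_i\phi_{J_i}(x)\cos2\pi\big(c_it+Ll(x-x_{J_i})^2/2\big).
\end{multline*}
Then $\abs{h}\le1+2\sqrt\delta$, and $h$ is a sum of boundedly many terms
\[
c\,\phi_J(x)\,e\big(\omega_0t+L\beta(x-x_J)^2/2\big)\quad\text{with $\abs{c}^2=\abs{\beta}$}.
\]
The corresponding intervals with centre $\omega_0$ and length $\abs{\beta}\abs{J}$ tile $\T$. By Fourier inversion for $\phi_J$ and the Fresnel integral, the transform of such a term has modulus
\[
\sqrt{L}\,\Big(\phi_J\big(x_J+(\omega-\omega_0)/\beta\big)+O\Big(L^{-1}\int\xi^2\abs{\widehat{\phi_J}(\xi)}\,d\xi\Big)\Big),
\]
in which the $O$-term is $O(\e)$. For $\abs{\omega}$ larger than a constant, two integrations by parts give the bound $O(\e^{-2}L^{-1}\omega^{-2})$. Hence $\norm{h}_*^2$ and $\norm{h}_2^2$ both equal $(1+O(\e))L$. Divide $h$ by $1+2\sqrt{\delta}$ and take its third tensor power. The proposition follows after adjusting $\delta$ and $m$.
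\end{proof}

\section{Sharpening a host}
\label{sec:sharpen}

To prove Proposition~\ref{pro:sharpen}, we round the Fourier transform at random. The resulting error is spread over a much larger region than the host itself, so we fill that region with translates.

\begin{proof}[Proof of Proposition~\ref{pro:sharpen}]
Put $\delta=2^{-a}$. Let $H$ be the third tensor power of the given host, let $B$ be its box, and put $\lambda=\abs{A}^{-1/2}\norm{H}_*$. It is convenient to write $t_0$ for the variable $k$. Let $H^\circ$ be the extension of $H$ that changes sign under translation by $L_d/\delta$ in $t_d$, for $0\le d\le3$. Let $H_1$ and $H_1^\circ$ be the convolutions of $H$ and $H^\circ$ with the Fej\'er kernel on $\R^3$ whose spectrum is $[-W,W]^3$. We can take $W=2^{O(m)}$ so large that $\abs{H_1^\circ-H^\circ}\le\e^{10}$.

Partition $\R^3\times\T$ into cuboids with sides $\delta/L_d$, one of which has a vertex at $0$. Their volume is $\Delta=\delta^4/\abs{B}$. The frequencies whose component in $\R^3\times\T$ is the centre of a cuboid form $\abs{A}/\Delta$ alias classes, and none of these classes is its own negative. The sum of $\abs{\widehat{H_1}}$ over a class is at most $\lambda$. Therefore each class carries a random function $Z$ with mean $\widehat{H_1}$ that has modulus $\lambda$ at one point, whose component in $\R^3$ lies in $[-W,W]^3$, and vanishes at all others. Indeed, pick each point with probability $\abs{\widehat{H_1}}/\lambda$ and use the phase of $\widehat{H_1}$, and with the remaining probability pick a fixed point and a random sign. Make conjugate choices on opposite classes and independent choices otherwise.

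Extend $Z$ so that it is constant on the cuboids, and let $G$ be its inverse Fourier transform. Then $G$ is real, $\norm{G}_*=\norm{G}_2=\norm{H}_*$, and
\[
G=K\cdot\prod_{d=0}^3\sinc(\delta t_d/L_d),
\]
where $K$ is the trigonometric polynomial with coefficients $\Delta Z$ at the centres. By Poisson summation, $\E K=H_1^\circ$. The contribution of one class to a value of $K$ is bounded by $\Delta\lambda\le2\delta^4$. Comparing it with its value at the most likely point, we find that its variance is at most $4\Delta^2(\lambda^2-\sum\abs{\widehat{H_1}}^2)$, the sum being over the class. By Parseval's identity, these variances add up to at most
\[
4\big(\Delta\norm{H}_*^2-\text{mean square of $H_1^\circ$}\big)=O(\delta^5).
\]
Bernstein's inequality, applied on a net of $2^{O(m)}$ points, gives a choice of $Z$ with $\abs{K-H^\circ}=O(\sqrt{\delta^5m})$ everywhere.

Let $\Gamma$ be the lattice of translations by multiples of $L_d$ in the variables $t_d$. We have $\sum_{i\in\Z}\sinc^2(x+\delta i)=1/\delta$. Moreover, for $0\le x\le\delta$, we have $\sinc x=1-O(\delta)$ and $\sinc(x+i)=O(\delta/\abs{i})$ for integers $i\ne0$. Hence, at every point,
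\begin{equation}
\sum_{c\in\Gamma}\abs{(G-H)(\,\cdot-c)}^2=O(\delta m).   \label{eqn:square_function}
\end{equation}
Put $G'=G\prod_d\psi(t_d/(J'L_d))$. For a suitable $J'=2^{O(m)}$, we have $\norm{G'}_2^2\ge(1-\e^2)\norm{G}_2^2$. Take an integer $J=2^{O(m)}$ with $J\ge\e^{-2}J'\abs{A}$ and a prime $p\in[J^4,(1+\e^2)J^4]$. Assign distinct elements $s_c\in\F_p$ to the points $c$ of a $J\times J\times J\times J$ array in $\Gamma$, and put
\[
h=\sum_c\pm\,G'(\,\cdot-c)\,\chi(y_1+s_cy_2).
\]
The translates of $H$ have disjoint supports. So, by~\eqref{eqn:square_function} and Hoeffding's inequality on a net, some choice of signs gives $\abs{h}\le1+O(m\sqrt\delta)$. The function $h$ vanishes outside a translate of a box of measure $(1+O(\e^2))J^4\abs{B}$. By~(G), as in Lemma~\ref{lem:operations}~(iii),
\[
\norm{h}_*^2\le p\norm{G}_2^2\quad\text{and}\quad\norm{h}_2^2=J^4(1-1/p)\norm{G'}_2^2.
\]
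Since $\norm{G}_2^2\ge(1-3\delta)\abs{B}$, a translate of $h/\max(1,\sup\abs{h})$ is the required host.
\end{proof}

\section{A cyclic product}
\label{sec:cycle}

This section and the next two are devoted to Proposition~\ref{pro:step}. We first improve the given host with the help of an auxiliary finite group $Y$. A function $F$ on $\R^3\times A'\times\Z\times Y$ can be expanded in the characters $\eta$ of $Y$. We call the coefficient of $\eta$, which is a function on $\R^3\times A'\times\Z$, the \emph{row} of $F$ at $\eta$.

\begin{proposition}
\label{pro:copy}
Let $\sqrt{\e}\le\delta\le2^{-12}$ and suppose that there is a $(\delta,\e)$-host of dimension $3$ and size $O(m)$. Then there are
\begin{itemize}
\item groups $A'=\prod_{d=1}^3\Z/P_d'\Z$ and $Y$ of coprime orders, where $P_3'$ is odd and $Y$ is a product of three cyclic groups of odd order,
\item a box $B'$ in $\R^3\times A'\times\Z$, with sides $L_d'$, such that $L_3'$ and all $L_d'P_d'$ are integers,
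\item real functions $F_0$ and $F_1$, smooth in $t$ and vanishing outside $B'\times Y$,
\item a partition $\widehat Y=Y_0\cup Y_1$ and a number $E'\approx\abs{B'}/\abs{Y}$
\end{itemize}
with the following properties, in which $F=F_0+F_1$.
\begin{enumerate}[(i)]
\item $\abs{F_0}\le1$, $\abs{F}\le1$, $\norm{F}_2^2\approx\abs{B'}$, and $\norm{F_1}_2^2\le2\delta\abs{B'}$.
\item The rows of $F_1$ vanish outside $Y_1$, and each satisfies $\norm{\,\cdot\,}_*^2\le E'$.
\item The rows of $F_0$ vanish outside $Y_0$. Their Fourier transforms are all bounded pointwise by $\abs{\widehat{h_0}}$ for a single function $h_0$ with $\norm{h_0}_*^2\le E'$.
\item The numbers $\abs{A'}$, $\abs{Y}$, $\abs{B'}$ and the Lipschitz constants of $F_0$ and $F_1$ are at most $\exp(O(m^2(\log m)^2))$.
\end{enumerate}
\end{proposition}

To dispose of $Y$, we take $R$ copies of $F$ and attach the group $Y$ of each copy to the real variables of the next copy, cyclically. It will turn out that the terms of the product with fewer than $R/2$ factors $F_1$ do not interfere with each other. The following lemma lets us discard the other terms without losing the bound $1$. Polynomials like the one in its proof are familiar from query complexity (see~\cite{BuhCleWolZal1999}, for example).

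\begin{lemma}
\label{lem:truncation}
There is a constant $c>0$ such that, for all large $R$, there are $\lambda_0,\dots,\lambda_R\in[-1,1]$ with $\lambda_k=1$ for $k\le cR$, with $\lambda_k=0$ for $k\ge R/2$, and with
\[
\bigg\lvert\sum_{Z\subseteq\{1,\dots,R\}}\lambda_{\abs{Z}}\prod_{i\notin Z}x_i\prod_{i\in Z}(y_i-x_i)\bigg\rvert\le1\quad\text{for all $x,y\in[-1,1]^R$}.
\]
\end{lemma}

\begin{proof}
Put $s=\lfloor cR\rfloor$. Let $T$ be the Chebyshev polynomial of degree $\lfloor R/4\rfloor$ for the interval $[2s,R]$. Then $\abs{T}\le1$ on this interval and $\abs{T}\ge\frac12(1+2\sqrt{s/R})^{\lfloor R/4\rfloor}$ on $[0,s]$. Define
\[
Q(x)=\sum_{k=0}^s(-1)^k\frac{T(x)}{T(k)}\prod_{\substack{0\le i\le2s\\i\ne k}}\frac{x-i}{k-i}.
\]
For $0\le x\le R$, the product is at most $(2R)^{2s}/(2s)!=\exp(O(Rc\log(1/c)))$ in modulus. So, for small $c$, the degree of $Q$ is less than $R/2$, we have $Q(k)=(-1)^k$ for $0\le k\le s$, and $\abs{Q(k)}\le1$ for all integers $k\in[0,R]$.

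Write $Q(x)=\sum_k\lambda_k(-2)^k\binom{x}{k}$. Since $(-2)^k\lambda_k$ is the $k$-th difference of $Q$ at $0$, the numbers $\lambda_k$ are as claimed. The sum in the lemma is affine in each variable, so it suffices to bound it for $x,y\in\{-1,1\}^R$. There it equals $\pm Q(k)$, where $k$ is the number of $i$ with $x_i\ne y_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:step}]
Apply Proposition~\ref{pro:copy} with $\delta=2^{-a}$. If $a_0$ is large, we can choose $R=O(m/a)$ such that Lemma~\ref{lem:truncation} applies and $2^R(2\delta)^{cR}\le\e$. Let $F_0^i$ and $F_1^i$, for $i\in\Z/R\Z$, be copies of $F_0$ and $F_1$ in separate variables, and put
\[
G=\sum_{Z\subseteq\Z/R\Z}\lambda_{\abs{Z}}\prod_{i\notin Z}F_0^i\prod_{i\in Z}F_1^i.
\]
Then $\abs{G}\le1$. The summands are orthogonal, so that
\[
\norm{G}_2^2\ge\norm{F}_2^{2R}-2^R(2\delta)^{cR}\abs{B'}^R\approx\abs{B'}^R.
\]

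We regard $G$ as a function of dimension $3R$, in which the $i$-th copy of $\R^3$ is matched with the $i$-th copy of $A'$ and the $(i-1)$-th copy of $Y$. The points of an alias class are then indexed by $(j_i)\in(\Z^3)^R$. At such a point, the $i$-th factor contributes the transform of its row at the character defined by $j_{i+1}$, evaluated at $(\xi_i-j_i,j_i,\theta_i)$. Only the set $Z(j)=\{i:j_{i+1}\in Y_1\}$ can contribute.

Fix the $\xi_i$ and $\theta_i$. By (ii) and (iii), there are probability distributions $\mu_{i,\eta}$ on $\Z^3$, equal for all $\eta\in Y_0$, such that the contribution of the $i$-th factor has modulus at most $(E'/\abs{A'})^{1/2}\mu_{i,j_{i+1}}(j_i)$. Draw $J_{i,\eta}$ from $\mu_{i,\eta}$, using for each $i$ a single draw for all $\eta\in Y_0$, and independent draws otherwise. Then
\[
\sum_{j:\ \abs{Z(j)}<R/2}\ \prod_i\mu_{i,j_{i+1}}(j_i)
\]
is the expected number of sequences $j$ with $\abs{Z(j)}<R/2$ and $j_i=J_{i,j_{i+1}}$ for all $i$. If $j$ and $j'$ are two such sequences, then some $i$ lies outside $Z(j)\cup Z(j')$, and so $j_i=j_i'$. This forces $j_{i-1}=j_{i-1}'$, and so on around the cycle. Hence the sum is at most $1$, and
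\[
\norm{G}_*^2\le(E'\abs{Y})^R\approx\abs{B'}^R.
\]
Apply Lemma~\ref{lem:operations}~(ii) to all real variables except the third one of the first copy. By~(iv), the result is a $(\sqrt{\e},\sqrt{\e})$-host of size $O(Rm^2(\log m)^2)$.
\end{proof}

\section{A martingale of chirps}
\label{sec:martingale}

We now begin the proof of Proposition~\ref{pro:copy}. Let $M=C_1m$, where $C_1$ is a large integer constant, and define the integer $b$ by $8M\le2^b<16M$. We replace $t_1$ and $x_1$ in the given host by $2^{M+1}t_1$ and $2^{M+1}x_1$, and denote the new function by $h$ and its box by $B$. Adjoin a variable $w\in\Z/2^{M+1}\Z$ to the first factor of $A$. The function $h\cdot(-1)^w$ has a single frequency in $w$, which confines the index $j_1$ in an alias class to one residue modulo $2^{M+1}$. This compensates for the dilation, and so
\begin{equation}
\norm{h\cdot(-1)^w}_*^2\le(1+\e)\norm{h}_2^2.   \label{eqn:main_tight}
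\end{equation}

Let $\Lambda$ be a power of two in $[m^3,2m^3)$. Let $\ell_0=2^{-O(m)}$ be a power of two that is at most $\e^32^{-M}/(1+\operatorname{Lip}h)$, and put $\ell_j=\ell_0\Lambda^{-2j}$ and $W_j=\Lambda/\ell_j$. Let $N=2^{\lceil C_2m\log m\rceil}$, where $C_2$ is so large that
\[
\e^{-2}\,2^{(b+2)M}\,W_M^3\,\abs{A}\,(1+\abs{B})\le N^{1/2}.
\]
In this section, $q_j$ are odd primes, $V_j$ are integers, and $E_j$ are real numbers, for $1\le j\le M$, such that
\begin{equation}
N^7\le q_j\le N^{11},\qquad V_j\ge N^{3/2},\qquad N^{-6}\le E_j/\abs{B}\le N^{-3}.   \label{eqn:parameters}
\end{equation}

Define the real function $g_0$ by $\widehat{g_0}(\omega)=\Lambda^{-1/2}e(-\omega\abs{\omega}/\Lambda)$ for $\abs{\omega}\le\Lambda/2$ and $\widehat{g_0}(\omega)=0$ otherwise, and put $g(t)=g_0(t)\psi(\e t)$. By van der Corput's first and second derivative tests,
\begin{equation}
\abs{g(t)}+\Lambda^{-1}\abs{g'(t)}=O\Big(\min\Big(1,\frac{1}{\sqrt{\Lambda}\,\operatorname{dist}(t,[0,1])}\Big)\Big).   \label{eqn:envelope}
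\end{equation}
In particular $\norm{g}_2^2=1-O(\e)$. Let $S_k(z)$ be the Rudin--Shapiro polynomial with $k$ terms, a Littlewood polynomial satisfying $\norm{S_k}_\infty\le5\sqrt{k}$~\cite{Rud1959}. For $v\in(\Z/V_j\Z)^3$, put
\[
c_j(v)=\prod_{d=1}^3K_d^{-1/2}S_{K_d}\big(e(W_jv_d/V_j)\big),\qquad K_d=\lfloor Q_dV_j/W_j\rfloor,
\]
where $Q_1=2^{M+1-j}$ and $Q_2=Q_3=1$.

For each $j$, we introduce uniformly distributed variables
\[
d_j\in\{-1,1\}^b,\qquad (y_j,y_j')\in\F_{q_j}^2,\qquad v_j\in(\Z/V_j\Z)^3.
\]
A \emph{cell} $C$ of level $j$ is given by a cube $t_C+[0,\ell_j)^3$ with $t_C\in\ell_j\Z^3$, together with values of $x\in A$, of $k\in[0,L_0)$, of $w$ modulo $2^j$, and of $d_1,\dots,d_{j-1}$. We only use cubes inside the box at distance more than $\ell_j/\e$ from its boundary. All cells of level $j$ have the measure $\abs{C}=\ell_j^3\abs{A}^{-1}2^{-j-b(j-1)}$, and we put $\rho_j=(E_j/\abs{C})^{1/2}$, so that $\rho_j\le1/N$. Let $g_C$ be the product of $\prod_dg((t-t_C)_d/\ell_j)$ and the indicator function of the prescribed values of the discrete variables.

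Fix $I\subseteq\{1,\dots,M\}$ and $a=(a_1,\dots,a_M)\in(\F_2^b)^M$, and write $d_j^{a_j}=\prod_id_{ji}^{a_{ji}}$. We define $\Phi_0=(1-\e)h\cdot(-1)^w$ and $\Phi_j=\Phi_{j-1}+D_j$, where $D_j=0$ for $j\in I$ and otherwise
\begin{equation}
D_j=2\rho_j(-1)^{\lfloor w/2^j\rfloor}d_j^{a_j}\operatorname{Re}\bigg[c_j(v_j)\sum_C\pm\,e\Big(\frac{y_j+k_Cy_j'}{q_j}\Big)S_{R_C}\big(e(y_j'/q_j)\big)\,g_C\bigg].   \label{eqn:increment}
\end{equation}
The sum is over the cells of level $j$. The signs and the integers $R_C$ and $k_C$ may depend on the variables $(y_i,y_i',v_i)$ with $i<j$ and $i\notin I$. The intervals $[k_C,k_C+R_C)$ are required to partition $[0,R_j)$, where $R_j=\sum_CR_C$. We call $R_j$ the \emph{load} and denote its mean by $\overline{R}_j$.

\begin{lemma}
\label{lem:martingale}
The signs and the integers $R_C$ can be chosen so that $\abs{\Phi_M}\le1$ and
\[
R_j\le N^6,\qquad E_j\overline{R}_j\le2^{-b-4}\abs{B}\qquad\text{for all $j\notin I$},
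\]
and so that $\norm{\Phi_M}_2^2\approx\abs{B}$ if $\abs{I}\le M/2$.
\end{lemma}

\begin{proof}
Put $G_j=1-\abs{\Phi_j}$, so that $G_0\ge\e$. We maintain the pointwise bounds
\begin{equation}
\abs{D_j}\le G_{j-1}/2\quad\text{and}\quad\abs{\nabla_tD_j}\le\Lambda G_{j-1}/\ell_j.   \label{eqn:step_bounds}
\end{equation}
Suppose that they hold at all levels below $j$. Then $G_i/G_{i-1}\in[1/2,3/2]$, and summing a geometric series gives $\abs{\nabla_tG_i}=O(\Lambda G_i/\ell_i)$ for $i<j$. So $G_i$ changes by a factor at most $2$ over a distance $\ell_{i+1}$. The same holds for $G_0$ over a distance $4\ell_0/\e$. Let $\abs{t-t'}\le4\ell_0/\e$ and let $k\ge0$ be minimal with $\abs{t-t'}\le\Lambda^{2k}\ell_j$. Comparison with $G_i$ for $i=\max(j-k-1,0)$ gives
\begin{equation}
\frac{G_{j-1}(t')}{G_{j-1}(t)}\le2\cdot3^k\le6\Big(1+\frac{\abs{t-t'}}{\ell_j}\Big)^{1/4},   \label{eqn:doubling}
\end{equation}
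when all other variables are fixed.

Let $j\notin I$. Let $G_C$ be the value of $G_{j-1}$ on the cell $C$ at $t_C$, and let $A_j\abs{B}$ be the mean of $\sum_CG_C^2\abs{C}$. With a small absolute constant $\theta_0$, put
\[
\theta^2=\min(\theta_0^2,\,2^{-b-4}/A_j)\quad\text{and}\quad R_C=\lfloor(\theta G_C/\rho_j)^2\rfloor.
\]
The two bounds on the load follow at once. Since $G_C\ge\e2^{-M}$, we have $\theta G_C\ge\rho_j$ and therefore $\rho_j^2R_C\ge\theta^2G_C^2/2$.

At a given point, the cells whose cubes contain $t$ or are adjacent to the cube containing $t$ contribute $O(\theta G_{j-1})$ to $D_j$. By~\eqref{eqn:envelope} and~\eqref{eqn:doubling}, the squares of all other contributions add up to $O(\theta^2G_{j-1}^2/\Lambda)$. The same estimates hold for $\ell_j\Lambda^{-1}\nabla_tD_j$. Choose the signs at random, separately for each value of $x$, $k$, $w$ modulo $2^j$, and the variables of lower levels. Apply Hoeffding's inequality to the sum over $C$ on a net of $N^{O(1)}$ points $(t,y_j')$. Since $\log N=o(\Lambda)$, we obtain~\eqref{eqn:step_bounds} if $\theta_0$ is small.

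Now let $\E$ denote the mean over $B$ and all other variables. Replacing $w$ by $w+2^j$ changes the sign of $D_j$ and fixes $\Phi_{j-1}$. Since $G_j\le G_{j-1}-D_j\operatorname{sgn}\Phi_{j-1}$, we get
\[
\E G_j^{1/2}\le\E G_{j-1}^{1/2}-\tfrac18\E\big(D_j^2\,G_{j-1}^{-3/2}\big).
\]
The mean of $D_j^2$ over $(y_j,y_j',v_j)$ is $2\rho_j^2\sum_CR_Cg_C^2$, because $R_j<q_j$. At least half of the integral of $g_C^2$ comes from the cube of $C$ and its neighbours, and the cubes cover all but a proportion $O(\e)$ of the box. So~\eqref{eqn:doubling} gives
\[
\E G_j^{1/2}\le(1-c\theta^2)\E G_{j-1}^{1/2}+O(\e)
\]
with an absolute constant $c>0$. If $\theta<\theta_0$, then $\E\Phi_j^2-\E\Phi_{j-1}^2=\E D_j^2\ge2^{-b-5}$. As $\E\Phi_0^2\ge1-2\delta$, this happens for at most $2^{b+6}\delta\le M/4$ levels. If $\abs{I}\le M/2$, then $\theta=\theta_0$ for at least $M/4$ levels, and $\E G_M^{1/2}$ is negligible provided that $C_1$ is large.
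\end{proof}

If we expand $S_{R_C}$ and the real part in~\eqref{eqn:increment}, then $D_j$ becomes a sum of $2R_j$ terms. Each has its own frequency in $(y_j,y_j')$ and has squared norm about $E_j$. The factor $c_j$ was included for the sake of the next lemma, in which
\[
A'=A\times\Z/2^{M+1}\Z\times\prod_{i=1}^M(\Z/V_i\Z)^3
\]
and the $V_i$ are distinct primes.

\begin{lemma}
\label{lem:tight}
Let $f$ be the function on $\R^3\times A'\times\Z$ that is the product of
\[
c_j(v_j)\prod_dg\big((t-t_C)_d/\ell_j\big),
\]
the indicator function of a value of $(x,k)$, a sum $\sum_l\zeta_l\,e(lw/2^{j+1})$ over the odd residues $l$ modulo $2^{j+1}$ with $\abs{\zeta_l}=1$, and, for each $i\ne j$, either the indicator function of a value of $v_i$ or $\chi(v_{i1})\chi(v_{i2})\chi(v_{i3})$. Then $\norm{f}_*\approx\norm{f}_2$.
\end{lemma}

\begin{proof}
We may replace $g$ by $g_0$. Then $\abs{\widehat f}$ is constant on its support, which has measure
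\[
\approx W_j^3\,K_1K_2K_3\,\abs{A}\,2^j\prod_{i\ne j}V_i^3\approx\abs{A'}.
\]
It remains to show that the support, taken half-open, meets each alias class at most once. The $d$-th coordinate of the index of such a point lies in a given half-open interval of length $W_j$ and in a given residue class modulo $Q_d$, and it is congruent modulo $V_j$ to $W_jl$ for some $l\in[0,K_d)$. If two such integers differ by $Q_du$, then $\abs{u}<W_j/Q_d$ and $u\equiv(l-l')W_j/Q_d\pmod{V_j}$. The two sides of this congruence differ by less than $K_dW_j/Q_d\le V_j$. So they are equal, and $u=0$.
\end{proof}

\section{Gauss sums}
\label{sec:gauss}

We complete the proof of Proposition~\ref{pro:copy} by placing the terms of many copies of $\Phi_M$ in distinct rows. These rows must all have the same norm and must fill nearly all of $\widehat Y$. A term of $D_j$ is much smaller than $\Phi_0$, so it has to occupy far fewer rows. To arrange this, we multiply $\Phi_M$ by a product of Legendre symbols and add discrete logarithms to $w$. The terms of level $j$ then cancel one of the Legendre symbols, while all other terms turn it into a nontrivial character.

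\subsection*{The group $Y$}

The quantitative form of Linnik's theorem~\cite[Corollary~18.8]{IwaKow2004} states that $\sum\log p$, over the prime powers $p^k\le x$ that are congruent to $1$ modulo $q$, is $\gg x/(\varphi(q)\sqrt{q})$ once $x$ exceeds a fixed power of $q$. Since $2^M=N^{o(1)}$, we can therefore choose primes $p_0,\dots,p_M$ congruent to $1$ modulo $2^{M+1}$, and further primes $V_j$, $r_{ji}$, and $q_j$, all distinct, such that
\begin{gather*}
p_0=N^{107+o(1)},\quad p_j=N^{46+o(1)},\quad V_j=N^{2+o(1)},\quad r_{ji}=N^{1+o(1)},\\
(1-1/N)\,p_j\le q_j^4V_j^3\le p_j
\end{gather*}
for $1\le j\le M$ and $1\le i\le b$. Then $q_j=N^{10+o(1)}$, and~\eqref{eqn:parameters} holds with
\begin{equation}
E_j=\frac{2^{b(j-1)}\,p_0}{p_j^2q_j^2}\,\norm{h}_2^2.   \label{eqn:def_E_j}
\end{equation}
Let
\[
Y=\F_{p_0}^2\times\prod_{j=1}^M\Big(\F_{p_j}^3\times\F_{q_j}^3\times\prod_{i=1}^b\F_{r_{ji}}^2\Big).
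\]
The coordinates in the four kinds of factors are $(z_{00},z_{01})$, $(z_{j0},z_{j1},z_{j2})$, $s_j=(s_{j1},s_{j2},s_{j3})$, and $(u_{ji},u_{ji}')$.

\subsection*{Blocks of frequencies}

A frequency in $\F_r^2$ of the form $(c,c(2l+o))$, with $c\ne0$, $0\le l<(r-1)/2$, and $o\in\{0,1\}$, is said to have the \emph{bit} $o$. The bits of a character of $Y$ at $r_{j1},\dots,r_{jb}$ form its $j$-th \emph{digit} $a_j\in\F_2^b$. If its frequency in $s_j$ is $(\eta_1,\eta_2,\eta_3)$, then its $j$-th \emph{tag} $\tau_j$ is $\eta_2/\eta_1$, or $\infty$ when $\eta_1=0$. All but a negligible proportion of the characters thus have a \emph{type} $\omega=(a,\tau)$. The distribution of the type is within negligible total variation of the uniform distribution, which we denote by $\nu$.

Level $j$ will move the digit $a_j$ to $0$, and it will record the digits $a_1,\dots,a_j$ in the $j$-th tag. For this purpose, fix maps $\mu_j:\F_{q_j}\cup\{\infty\}\to(\F_2^b)^j$ whose fibres have sizes differing by at most $1$. For a type $\omega$, let $I(\omega)$ be the smallest set that contains every $i$ with $a_i=0$ and that contains, along with $j$, every $i<j$ with $\mu_j(\tau_j)_i=0$. The \emph{block} of $\omega$ is the set of types that have the same digits as $\omega$ and the same tags $\tau_i$ for $i\in I(\omega)$. The set $I(\omega)$ is constant on a block $\Bc$, and we denote it by $I(\Bc)$. The blocks partition the set of types.

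We can find $I(\omega)$ by inspecting first $a$ and then $\mu_j(\tau_j)$ for each index $j$ found so far. If $\abs{I(\omega)}\ge k$, then the first $k$ vectors inspected contain at least $k$ zero digits. Hence
\begin{equation}
\nu\{\omega:\abs{I(\omega)}\ge k\}\le2\binom{kM}{k}2^{-bk}\le2^{1-k}.   \label{eqn:progeny}
\end{equation}

Call a block \emph{proper} if none of its fixed tags is $\infty$. To a proper block $\Bc$ with digits $a$ we attach the martingale of Lemma~\ref{lem:martingale} for $a$ and $I=I(\Bc)$. For each $j\notin I$, we shall need a set $T(\Bc,j)$ of finite tags in $\mu_j^{-1}(a_1,\dots,a_j)$ with
\begin{equation}
\abs{T(\Bc,j)}=\bigg\lceil\frac{2p_0\overline{R}_j}{p_j^2q_j}+\frac{q_j}{\sqrt{N}}\bigg\rceil.   \label{eqn:number_of_tags}
\end{equation}
Such a set exists, since Lemma~\ref{lem:martingale} and~\eqref{eqn:def_E_j} show that the first summand is at most $2^{-bj}q_j/4$. Let $\Omega(\Bc,j)$ be the set of types whose $j$-th digit is $0$, whose $j$-th tag is in $T(\Bc,j)$, and which agree with $\Bc$ in the digits above $j$ and in the tags indexed by $I(\Bc)$. For $\omega\in\Omega(\Bc,j)$, the block $\Bc$ contains the type $\omega^{(j)}$ obtained from $\omega$ by replacing its first $j$ digits by $\mu_j(\tau_j)$. It follows that $I(\omega)\supseteq I(\Bc)\cup\{j\}$, so that $\Omega(\Bc,j)$ is a union of blocks. If $\Bc$ is not proper or $j\in I(\Bc)$, then we let $\Omega(\Bc,j)$ be empty.

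The quantity $\sum_{a_i=0}2^i$ is larger on $\Omega(\Bc,j)$ than on $\Bc$. We can therefore define recursively a block to be \emph{free} if it is contained in no $\Omega(\Bc,j)$ with $\Bc$ free. Blocks without a zero digit are free, so the free blocks have total measure at least $7/8$.

\begin{lemma}
\label{lem:partition}
The free blocks $\Bc$, together with their sets $\Omega(\Bc,j)$, partition the set of types.
\end{lemma}

\begin{proof}
We only need to show that the sets $\Omega(\Bc,j)$ are disjoint. Let $\omega$ lie in $\Omega(\Bc,j)$ and in $\Omega(\Bc',j')$, where $\Bc$ and $\Bc'$ are free. If $j=j'$, then both blocks contain $\omega^{(j)}$ and so are equal. If $j<j'$, then $\omega^{(j)}$ has the same tags as $\omega$ and the same digits from position $j'$ on. Hence $\omega^{(j)}\in\Omega(\Bc',j')$, which is impossible since $\Bc$ is free.
\end{proof}

\subsection*{Pieces}

Put $X_1=N^{93}$ and $X_2=\lfloor p_0/X_1\rfloor$. A \emph{piece} $\pi$ consists of a proper free block $\Bc$, with digits $a$, set $I$, and tags $(\tau_j)_{j\in I}$, together with integers
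\[
\kappa_1\in[0,X_1),\quad\kappa_2\in[0,X_2),\quad l_{ji}\in[0,(r_{ji}-1)/2),\quad n_j\in[0,q_j),
\]
the last of which are present for $j\notin I$. Write $\kappa=\kappa_1+X_1\kappa_2$, and let $\alpha_j\in\F_{p_j}^2$ be the pair of the last two digits of $\kappa_1$ in base $p_j$. For $j\notin I$, we call $(s_j,v_j)$ the $j$-th \emph{selector} and define the $j$-th \emph{direction} to be
\[
\sigma_j=\iota_j(s_j,v_j,n_j)+\xi_j(\kappa_2).
\]
Here $\iota_j$ is a fixed injection into $\F_{p_j}$, and the shifts $\xi_j(\kappa_2)\in\F_{p_j}$ will be chosen for each block below. Put
\[
U_j=\begin{cases}
\chi(z_{j1}+\sigma_jz_{j2})\,\chi(z_{j0}+\alpha_{j1}z_{j1}+\alpha_{j2}z_{j2})&\text{for $j\notin I$},\\[.5ex]
\chi(s_{j1}+\tau_js_{j2})\,\chi(s_{j3})\,\chi(z_{j0}z_{j1}z_{j2})\,\chi(v_{j1}v_{j2}v_{j3})&\text{for $j\in I$},
\end{cases}
\]
and
\[
U=\chi(z_{01})\,\chi(z_{00}+\kappa z_{01})\prod_{j=1}^MU_j\prod_{j,i}\chi\big(u_{ji}+(2l_{ji}+a_{ji})u_{ji}'\big).
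\]
We define $F_\pi$ to be $U\Phi_M$, after making in $\Phi_M$ the substitutions
\begin{align*}
w&\mapsto w+\ind(z_{01})+\sum_{j\notin I}2^j\ind(z_{j1}+\sigma_jz_{j2}),\\
d_{ji}&=\chi(u_{ji}+2l_{ji}u_{ji}')\,\chi\big(u_{ji}+(2l_{ji}+1)u_{ji}'\big),\\
y_j&=c(s_{j1}+\tau s_{j2})+k_0s_{j3},\qquad y_j'=s_{j3}\qquad(j\notin I).
\end{align*}
Here $\ind$ is a discrete logarithm, reduced modulo $2^{M+1}$. If a linear form occurring in the first two substitutions vanishes, then we assign to it a uniformly random logarithm, use the corresponding sign for its Legendre symbol wherever that occurs, and take the mean. Thus $\abs{F_\pi}\le1$. When $F_\pi$ is expanded in multiplicative characters of these forms, the convention says that a nontrivial character vanishes at $0$ and the trivial character is identically $1$.

The pair $(\tau,c)$ in the third substitution, with $\tau\in T(\Bc,j)$ and $1\le c\le(q_j-1)/2$, is called the \emph{track}, and $k_0$ is called the \emph{start}. The terms of $D_j$ have the frequencies
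\begin{equation}
\pm(c,\,c\tau,\,k_0+k),\qquad0\le k<R_j,   \label{eqn:labels}
\end{equation}
in $s_j$. The track and the start depend on $\kappa_1$, $\kappa_2$, $n_j$, and the vector $\sigma$ of the directions $\sigma_i$ with $i<j$ and $i\notin I$, in the following way.

Each pair $(\kappa_1,n_j)$ receives a list of
\[
\bigg\lceil\frac{X_2(\overline{R}_j+N^4)}{q_j-N^6}\bigg\rceil+1
\]
tracks, such that pairs with the same $\alpha_j$ receive disjoint lists. There are at most $\lceil X_1/p_j^2\rceil q_j$ such pairs and each tag provides $(q_j-1)/2$ tracks. So this requires at most $2p_0\overline{R}_j/(p_j^2q_j)+q_jN^{-1+o(1)}$ tags, and~\eqref{eqn:number_of_tags} is sufficient. Now fix $\kappa_1$, $n_j$, and $\sigma$. For each $\kappa_2$, at most one choice of $(s_i,v_i,n_i)_{i<j,\,i\notin I}$ gives the directions $\sigma$. This choice determines a load $R_j$, which we take to be $0$ if there is no such choice. For $\kappa_2=0,1,\dots$ in turn, allot the next $R_j$ unused places among the $q_j$ places of the current track, the first of these places being the start. Afterwards, pass to the next track if fewer than $N^6$ places remain.

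\begin{lemma}
\label{lem:balance}
The shifts $\xi_j(\kappa_2)$ can be chosen so that no list of tracks is ever exhausted.
\end{lemma}

\begin{proof}
Extend the lists arbitrarily, and choose all shifts independently and uniformly. Fix $j$, $\kappa_1$, and $\sigma$, and condition on the shifts belonging to $0,\dots,\kappa_2-1$. This determines all tracks and starts for $\kappa_2$, at every level $i$, as functions of $n_i$ and the directions. If there is a choice of $(s_i,v_i,n_i)$ giving $\sigma$, then it is uniformly distributed. Since $c\ne0$, so are the variables $(y_i,y_i',v_i)$. Hence the load for $\kappa_2$ has conditional mean at most $\overline{R}_j$, and it lies in $[0,N^6]$. By Azuma's inequality, the sum of these loads exceeds $X_2(\overline{R}_j+N^4)$ with probability at most $\exp(-X_2/(2N^4))\le\exp(-N)$. There are only $N^{O(M)}$ triples $(j,\kappa_1,\sigma)$.
\end{proof}

Place the functions $F_\pi$ side by side, by translating them by consecutive multiples of $L_0$ in the variable $k$. Let $F$ be their sum and let $B'$ be the union of the translated boxes. Let $F_0$ be the part of $F$ that comes from the functions $\Phi_0$, and put $F_1=F-F_0$.

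\begin{proof}[Proof of Proposition~\ref{pro:copy}]
There are $N^{O(Mb)}$ pieces, which gives~(iv). We have already seen that $\abs{F}\le1$, and likewise $\abs{F_0}\le1$. The substitution for $(y_j,y_j')$ involves only $s_j$ and earlier selectors. So, apart from the negligible set on which a linear form vanishes, the substitutions preserve the uniform distribution. Hence $\norm{F_0}_2^2\ge(1-\delta-O(\e m^{O(1)}))\abs{B'}$, and $\norm{F_\pi}_2^2\approx\abs{B}$ whenever $\abs{I}\le M/2$. The number of pieces belonging to a proper free block is proportional to $\prod_{j\notin I}q_j$, and so to the measure of the block up to a factor $\approx1$. By~\eqref{eqn:progeny}, a negligible proportion of the pieces have $\abs{I}>M/2$. Therefore $\norm{F}_2^2\approx\abs{B'}$. This proves~(i), once we know that $F_0$ and $F_1$ have no row in common.

\emph{The terms.} Split the part of $F_\pi$ coming from $\Phi_0$ according to the values of all selectors. Split the part coming from $D_j$ according to the values of all selectors except the $j$-th, and according to the frequency~\eqref{eqn:labels}. We call the resulting functions the \emph{terms} of level $0$ and of level $j$. Before the substitutions, a term of level $j\ge0$ depends on $w$ through a function
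\[
\pm\,2^{-j}\sum_{l\text{ odd}}e\big(l(w-w_C)/2^{j+1}\big),
\]
where $l$ runs modulo $2^{j+1}$. After the substitution, the $l$-th summand multiplies the first Legendre symbol in $U_i$ (for $i=0$, the symbol $\chi(z_{01})$) by the character $e(l\,2^{i-j-1}\ind(\cdot))$. This character is trivial for $i>j$, equals $\chi$ for $i=j$, and has order at least $4$ for $i<j$. So the product is trivial if and only if $i=j$. By~(G), a term of level $j$ has the following frequencies in $Y$, where $c'$ and $c''$ range over all nonzero elements.
\begin{itemize}
\item In $z_0$: the points $(c',c'\kappa)$ if $j=0$, and $(c',c'\kappa+c'')$ if $j>0$.
\item For $i\notin I$ with $i\ne0,j$: the points $c'(1,\alpha_i)+c''(0,1,\sigma_i)$ in $z_i$, and all frequencies in $s_i$.
\item For $i\in I$: the frequencies in $z_i$ with no zero coordinate, and the points $(c',c'\tau_i,c'')$ in $s_i$.
\item For $i=j>0$: the points $c'(1,\alpha_j)$ in $z_j$, and one of the points~\eqref{eqn:labels} in $s_j$.
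\item In the variables $u,u'$: the frequencies with the parameters $l$ of the piece whose $i$-th digit is $a_i$ for $i>j$, is $0$ for $i=j$, and is arbitrary for $i<j$.
\end{itemize}

\emph{Distinct terms have no row in common.} The rows of a term have types in $\Bc$ if its level is $0$, and in $\Omega(\Bc,j)$ if its level is $j>0$. By Lemma~\ref{lem:partition}, a row determines the block and the level. It also determines the parameters $l$. At level $0$, it determines $\kappa$, hence all $\alpha_i$, hence all directions, and hence the $n_i$ and the selectors. At level $j>0$, it determines $\alpha_j$, the sign in~\eqref{eqn:labels}, the track, and the place on the track. From $\alpha_j$ and the track we find $\kappa_1$ and $n_j$, hence all $\alpha_i$, and hence the directions $\sigma_i$ for $i\ne j$. Now the place on the track gives $\kappa_2$, and then the directions give the remaining $n_i$ and the selectors. Let $Y_0$ be the set of characters at which $F_0$ has a nonzero row, and let $Y_1$ be its complement.

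\emph{All rows have nearly the same norm.} By~(G), an index $i\notin I$ with $i\ne0,j$ contributes the factor $V_i^{-3}q_i^{-6}p_i^{-2}\approx q_i^{-2}p_i^{-3}$ to the squared norm of a row. An index $i\in I$ contributes $(1-1/V_i)^3q_i^{-2}p_i^{-3}$. So a row of level $0$ has squared norm $\approx E$, where
\[
E=\frac{\norm{h}_2^2}{p_0}\prod_{i=1}^M\frac{1}{q_i^2p_i^3}\prod_{i,i'}\frac{1}{r_{ii'}}.
\]
A row of level $j>0$ has squared norm
\[
\approx\frac{\rho_j^2\,\ell_j^3}{\abs{A}\,2^j\,4^{b(j-1)}\,p_0^2\,p_j}\prod_{i\ne j}\frac{1}{q_i^2p_i^3}\prod_{i,i'}\frac{1}{r_{ii'}},
\]
and this expression equals $E$ by~\eqref{eqn:def_E_j}. Such a row is a multiple of a function of the kind considered in Lemma~\ref{lem:tight}, so it satisfies $\norm{\,\cdot\,}_*^2\approx E$. A row of level $0$ is a multiple of a translate of $h\cdot(-1)^w$, times indicator functions or Legendre symbols in the $v_i$. So the transforms of all rows of level $0$ are bounded by that of a single multiple $h_0$ of $h\cdot(-1)^w$ times the indicator function of $v=0$, and $\norm{h_0}_*^2\approx E$ by~\eqref{eqn:main_tight}. This proves (ii) and (iii) with some $E'\approx E$.

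\emph{Nearly all rows are used.} We count rows as a proportion of $\widehat Y$. For $i\notin I$ with $i\ne0,j$, there are $q_i^4V_i^3\approx p_i$ choices of $n_i$ and the $i$-th selector, and each gives a proportion $\approx1/p_i$ of the frequencies in $(z_i,s_i)$. Each $i\in I$ gives a proportion $\approx1/q_i$, and each prescribed bit gives a proportion $\approx1/2$ after summing over the corresponding parameter $l$. There are $\approx p_0$ values of $\kappa$. It follows that the terms of level $0$ belonging to $\Bc$ use a proportion $\approx\nu(\Bc)$, and that those of level $j$ use a proportion
\[
\approx\frac{p_0\cdot q_j\cdot2\overline{R}_j}{p_j^2q_j^3}\,2^{b(j-1)}\nu(\Bc).
\]
On the other hand, $\nu(\Omega(\Bc,j))\approx\abs{T(\Bc,j)}\,q_j^{-1}2^{b(j-1)}\nu(\Bc)$. By~\eqref{eqn:number_of_tags} and the inequality $2^{bM}\le\e\sqrt{N}$, the differences add up to a negligible quantity. The blocks that are not proper have negligible measure. So, by Lemma~\ref{lem:partition}, the number of nonzero rows of $F$ is $\approx\abs{Y}$. We conclude that $E\abs{Y}\approx\norm{F}_2^2\approx\abs{B'}$.
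\end{proof}

\section{Littlewood polynomials}
\label{sec:rounding}

It remains to prove Proposition~\ref{pro:round} and Corollary~\ref{cor:psl}. Both proofs end with the following standard step.

\begin{lemma}
\label{lem:rounding}
Let $n\ge2$, let $b_0,\dots,b_{n-1}\in[-1,1]$, and suppose that $\sum_k(1-b_k^2)\le V$, where $V\ge\log n$. Then the $b_k$ can be replaced by signs in such a way that the values of $\sum_kb_kz^k$ on the unit circle and the autocorrelations $C(u)$ with $u\ne0$ change by $O(\sqrt{V\log n})$.
\end{lemma}

\begin{proof}
Choose independent signs $b_k+\xi_k$ with $\E\xi_k=0$. Apply Bernstein's inequality to $\sum_k\xi_kz^k$ on a net of $n^2$ points, and to $\sum_k\xi_kb_{k\pm u}$ and $\sum_k\xi_k\xi_{k+u}$. The last of these splits into two sums of independent terms.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:round}]
Let $h$ be the host and put $\eta=\e^{1/4}$. For a prime $p$, put $L=(p\abs{A}\abs{B})^2$ and $n'=pL$. If $C$ is large, we can choose $p>\abs{A}/\e$ such that
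\[
(1+3\eta^{1/4})\,n'\le n\le(1+4\eta^{1/4})\,n'.
\]
Apply Lemma~\ref{lem:operations}~(iii) to $h\otimes h$. Then apply Lemma~\ref{lem:operations}~(ii) in both real variables, with the same offsets for all $s$. We obtain polynomials $P_s(\theta)=\sum_{k<L}b_{s,k}e(k\theta)$, for $0\le s<p$, with $b_{s,k}\in[-1,1]$ and
\begin{equation}
\sum_s\abs{P_s(\theta)}\le\lambda,\qquad\sum_s\norm{P_s}_2^2\ge(1-3\e)n',\qquad\lambda^2=(1+3\e)n'.   \label{eqn:separated}
\end{equation}
We shall construct a smooth function of modulus one whose Fourier coefficients, multiplied by $\lambda$, are close to those of $\sum_s\pm\,e(sL\theta)P_s(\theta)$.

Let $K=2\lceil\eta^3n'\rceil$, so that $L/K\le\eta$. Divide $\T$ into $K$ arcs with centres $\theta_i=(i+1/2)/K$. Let $\beta:[-1/2,1/2]\to[0,\pi/2]$ be smooth and even, equal to $0$ for $\abs{x}\le1/2-2\eta^2$ and to $\pi/2$ for $\abs{x}\ge1/2-\eta^2$, with $\beta'=O(\eta^{-2})$ and $\beta''=O(\eta^{-4})$. Put $\phi=\cos\beta$, extended by zero. Let $\sigma_s$ be signs, to be specified. By~\eqref{eqn:separated}, for each $i$ there is a random pair $(s_i,\zeta_i)$ with $\abs{\zeta_i}=1$ and
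\[
\E\big(\lambda\zeta_i\,[s_i=s]\big)=\sigma_s\,e(sL\theta_i)P_s(\theta_i)\quad\text{for all $s$},
\]
where the bracket is an indicator function. We choose these pairs as in Section~\ref{sec:sharpen}, conjugate on opposite arcs and independent otherwise.

Attach an independent random sign $\tau$ to each endpoint of an arc in $[0,1/2]$. On the half of the $i$-th arc next to this endpoint, put
\[
\Psi(\theta)=\zeta_i\,e\big(s_iL(\theta-\theta_i)\big)\,e\big(\tau\beta(K(\theta-\theta_i))/(2\pi)\big).
\]
Within distance $\eta^2/K$ of the endpoint, the expressions on its two sides are both $\tau$ times a function not involving $\tau$. There we replace these two functions by a smooth function of modulus one that joins them. We extend $\Psi$ by $\Psi(-\theta)=\overline{\Psi(\theta)}$, choosing the joins at $0$ and $1/2$ symmetrically. Since $\eta^2/K$ is of order $1/(\eta n')$, this can be done so that locally $\Psi=e(\varphi)$ with
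\begin{equation}
-O(\eta)\le\varphi'/n'\le1+O(\eta)\quad\text{and}\quad\varphi''=O(\eta n'^2).   \label{eqn:phase}
\end{equation}

The Fourier coefficients of $\Psi$ are real. We claim that the choices can be made so that
\begin{equation}
\lambda\abs{\widehat\Psi(k)}\le1+O(\sqrt{\eta\log n})\quad\text{for $\abs{k}\le2n$}.   \label{eqn:coefficients}
\end{equation}
The mean of $\Psi$ over the signs $\tau$ is
\[
\Psi_0(\theta)=\sum_i\zeta_i\,e\big(s_iL(\theta-\theta_i)\big)\,\phi\big(K(\theta-\theta_i)\big).
\]
Each sign $\tau$ contributes $O(\lambda\eta^2/K)$ to a coefficient of $\lambda(\Psi-\Psi_0)$, and the squares of these contributions add up to $O(\eta)$. Each pair $(s_i,\zeta_i)$ contributes at most $\lambda/K=O(\eta)$ to a coefficient of $\lambda\Psi_0$. As in Section~\ref{sec:sharpen}, the variances of these contributions add up to
\[
O\Big(K^{-2}\sum_i\Big(\lambda^2-\sum_s\abs{P_s(\theta_i)}^2\Big)\Big)=O(\e n'/K)=O(\eta).
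\]
Finally, the mean of $\lambda\widehat{\Psi_0}(k)$ is
\[
\sum\sigma_s(-1)^l\,b_{s,k'}\,\widehat\phi(l+k'/K),
\]
where the sum is over the solutions of $k=sL+k'+lK$ with $0\le k'<L$. Each $l$ and each $s$ occurs at most once. The summand with $l=0$ has modulus at most $1$. For $l\ne0$ and $0\le x\le\eta$, comparison with $\sinc$ gives
\[
\widehat\phi(l+x)=O\big(\eta/\abs{l}+\min(\eta^2,1/\abs{l})\big),
\]
and so the squares of the other summands add up to $O(\eta^2)$. Choosing first the $\sigma_s$, then the pairs, and then the signs $\tau$, we obtain~\eqref{eqn:coefficients} from the inequalities of Hoeffding and Bernstein.

Let $\widehat V:\R\to[0,1]$ be a smooth function that equals $1$ on $[-\eta^{1/4}/2,1+\eta^{1/4}/2]$, vanishes outside $[-\eta^{1/4},1+\eta^{1/4}]$, and has $k$-th derivative $O_k(\eta^{-k/4})$. Then $\int x^2\abs{V(x)}\,dx=O(\eta^{-1/2})$. By Taylor's theorem and~\eqref{eqn:phase},
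\[
\sum_k\widehat V(k/n')\widehat\Psi(k)e(k\theta)=\int V(x)\Psi(\theta-x/n')\,dx=\Psi(\theta)+O(\eta^{1/2}).
\]
Multiply the left hand side by $\lambda$, divide it by the bound in~\eqref{eqn:coefficients}, shift it, and pad it with zeros. This gives a polynomial of length $n$, with coefficients $b_k\in[-1,1]$, whose modulus is $(1+O(\eta^{1/4}))\sqrt{n}$ on the unit circle. By Parseval's identity, $\sum_k(1-b_k^2)=O(\eta^{1/4}n)$. Lemma~\ref{lem:rounding} now gives a Littlewood polynomial with relative error $O(\eta^{1/8}\sqrt{\log n})$, which is at most $2^{-m/40}$.
\end{proof}

To prove Corollary~\ref{cor:psl}, we add Gaussian noise whose expected autocorrelations cancel those of a flat polynomial.

\begin{proof}[Proof of Corollary~\ref{cor:psl}]
Let $\gamma<\gamma'<\gamma_0$, and put $\eta=\exp(-(\log n)^{\gamma'})$ and $n'=\lfloor(1-\sqrt\eta)n\rfloor$. By Theorem~\ref{thm:main}, there is a binary sequence $(a_k)$ of length $n'$ whose autocorrelations satisfy $\sum_{u\ne0}C(u)e(u\theta)=O(\eta n)$ uniformly in $\theta$. Put $\rho(u)=-C(u)/(n-\abs{u})$ for $0<\abs{u}<n'$ and $\rho(u)=0$ for $\abs{u}\ge n'$.

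On $[-n',n']$, the function $\abs{u}/n'$ is the sum of a Fourier series whose coefficients have absolute sum $1$. By expanding in a geometric series, we see that the same holds for $1/(n-\abs{u})$, with absolute sum at most $1/(n-n')$. Therefore $\sum_{u\ne0}\rho(u)e(u\theta)=O(\sqrt\eta)$. So, for a suitable value $\rho(0)=O(\sqrt\eta)$, the function $\rho$ is the covariance of a centred stationary Gaussian sequence $(X_k)$ with spectral density $O(\sqrt\eta)$.

Put $a_k=0$ for $k\ge n'$, and consider the sequence $(a_k+X_k)_{0\le k<n}$. Its autocorrelation at $u\ne0$ is a quadratic polynomial in Gaussian variables, with mean $0$ and variance $O(\sqrt\eta\,n)$. Such a polynomial has exponential tails on the scale of its standard deviation. Hence, with positive probability, all these autocorrelations are $O(\eta^{1/4}\sqrt{n}\log n)$ and all $X_k$ are $O(\eta^{1/4}\log n)$. Divide the sequence by $1+\max_k\abs{X_k}$ and apply Lemma~\ref{lem:rounding} with $V=O(\eta^{1/4}n\log n)$. The resulting binary sequence has peak sidelobe level $O(\eta^{1/8}\sqrt{n}\log n)$.
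\end{proof}

\end{document}
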